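\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dt}{\delta}
\newcommand{\lm}{\lambda}
\newcommand{\CA}{$C^*$-algebra}
\newcommand{\Nil}{\operatorname{Nil}}
\newcommand{\spec}{\operatorname{sp}}
\newcommand{\spr}{\operatorname{spr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\nul}{\operatorname{nul}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}

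\title{Tracial approximate divisibility and limits of nilpotents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the norm closure of the nilpotent elements in every ${\rm II}_1$ factor. An element $x$ belongs to it if and only if its Fuglede--Kadison determinant satisfies $\Delta(x-z)\ge |z|$ for all $z\in\C$, with equality off the spectrum. The same condition for each trace, together with the vanishing of the index, describes the closure in every finite unital separable simple exact tracially approximately divisible \CA\ of real rank zero.
\end{abstract}

\section{Introduction}

Norm limits of nilpotent operators are the subject of the seventh of Halmos's ten problems \cite{Hal}. Herrero proved in \cite{He1} that a normal operator on Hilbert space is such a limit exactly when its spectrum is connected and contains zero. The general case was settled by Apostol, Foia\c{s} and Voiculescu in \cite{AFV}: the spectrum and the essential spectrum must be connected and contain zero, and the semi-Fredholm index must vanish wherever it is defined.

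The problem changes in the presence of a trace. A limit $x$ of nilpotents satisfies $\tau(x^j)=0$ for all $j\ge1$, and no condition on the spectrum detects this (see \cite{He2} for a related obstruction). Skoufranis studied the problem for normal elements of operator algebras in \cite{Sk1} and \cite{Sk2}. He solved it for von Neumann algebras of types I and III with separable predual, and for unital purely infinite simple \CA s. For finite algebras he obtained obstructions and examples. To our knowledge, no characterization has been available in any ${\rm II}_1$ factor or any UHF algebra, even for normal elements.

We give one here, for arbitrary elements. We show that an element $x$ of a ${\rm II}_1$ factor is a norm limit of nilpotents if and only if
\[
\Delta(x-z)\ge |z|\ \text{ for all } z\in\C
\qquad\text{and}\qquad
\Delta(x-z)=|z|\ \text{ for all } z\notin\spec(x)
\]
(see Corollary \ref{Cfactor}). In the language of potential theory, the Brown measure of $x$ must be a Jensen measure for the origin on every neighborhood of the spectrum. This is a special case of a theorem on simple \CA s of real rank zero, in which the conditions are imposed for every trace and an index condition is added (see Theorem \ref{Tmain}). The theorem covers finite exact tracially approximately divisible \CA s of real rank zero, with no restriction on the trace simplex (see Corollary \ref{Ctad}). In particular it covers all unital simple infinite-dimensional AF algebras. We do not treat algebras without real rank zero, such as the Jiang--Su algebra.

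Our strategy comes from the work of Fu, Li and Lin on stable rank one \cite{FLL}. There one works with matrices on a tracially large part of the algebra. The remainder is small in the Cuntz sense, so comparison moves it into a corner reserved in advance, and nilpotent pieces are then used to control the spectrum (Section 3, Lemma 6.1 and Theorem 6.4 of \cite{FLL}). In that paper the aim is to remove one point from the spectrum. Here we must remove all points but one. We reserve a corner on which $x$ is almost a normal matrix, make $x$ nilpotent outside this corner and a Cuntz-null remainder, and let the corner absorb the remainder. The central matrix algebras of \cite[Theorem 4.11]{FLL} allow us to do this for all traces at once. The other main inputs are the invariant projections of Haagerup and Schultz \cite{HS2} and Poletsky's theorem on analytic discs \cite{Pol}.

Section 2 fixes notation and recalls the determinant. In Section 3 we decide which eigenvalue distributions come from normal matrices close to nilpotents (see Proposition \ref{Pcone}). Section 4 proves the absorption result (see Proposition \ref{Pabs}). In Section 5 we obtain nilpotence on a tracially large part (see Proposition \ref{Ptracial}). The main theorem is proved in Section 6, and Section 7 contains examples.

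\section{Preliminary}

\begin{nota}
Let $A$ be a unital \CA. We write $\Nil(A)$ for its set of nilpotent elements, $GL_0(A)$ for the identity component of its invertible group, and $T(A)$ for its tracial state space. For $a\in A$, put $\nu(a)=\dist(a,\Nil(A))$, and let $\spr(a)$ be the spectral radius. A scalar matrix $n\in M_k$ is identified with $n\otimes 1\in M_k(A)$, and $n^{(N)}$ is the direct sum of $N$ copies of $n$. The nilpotent Jordan block of size $N$, with entries $1$ at the places $(j,j+1)$, is denoted by $J_N$.

The open disc with center $\lm$ and radius $t$ is $D(\lm,t)$, and $\D=D(0,1)$. For $X\subset\C$, let $X_t=\{z:\dist(z,X)<t\}$. A subset $I\subset X$ is $t$-dense in $X$ if $X\subset I_t$. A domain is a connected open set. For a bounded real function $u$, put $\osc u=\sup u-\inf u$.
\end{nota}

\begin{df}\label{Dtri}
A projection $p$ is $a$-invariant if $(1-p)ap=0$. If moreover $a^dp=0$ for some $d$, we say that $a$ is nilpotent on $p$. Let $p_1,\dots,p_l$ be projections with sum $1$. We call $a$ triangular with respect to $(p_1,\dots,p_l)$ if $p_iap_j=0$ for $i>j$. Its diagonal blocks are the elements $p_jap_j\in p_jAp_j$.

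The spectrum of a triangular element lies in the union of the spectra of its diagonal blocks, and the element is nilpotent if they all are. If $A$ is finite and a triangular element $a$ is invertible, then its diagonal blocks are invertible, with inverses of norm at most $\|a^{-1}\|$.
\end{df}

\begin{df}\label{Ddet}
Let $M$ be a von Neumann algebra with a faithful normal finite trace $\tau$. Corners of $M$ carry the restriction of $\tau$, without renormalization. For $a\in M$, let $\rk(a)$ be the trace of the support projection of $a$, and put
\[
\nul(a)=\tau(1)-\rk(a),\qquad L(a)=\tau(\log|a|)\in[-\infty,\infty).
\]
If $\tau(1)=1$, then $\Delta(a)=\exp L(a)$ is the Fuglede--Kadison determinant. For $\tau\in T(A)$, the determinant $\Delta_\tau$ and the rank are computed in $\pi_\tau(A)''$. We use the following facts from \cite{FK}, \cite{Br} and \cite{HS1}.

(1) $L(ab)=L(a)+L(b)$, and $L$ is monotone on positive elements. It is upper semicontinuous in norm and continuous at invertible elements. If $\|s\|<1$, then $L(1+s)={\rm Re}\,\tau(\log(1+s))$.

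(2) If $a$ is triangular, then $L(a)$ is the sum of the values of $L$ on the diagonal blocks.

(3) The function $\zeta\mapsto L(a+\zeta b)$ is subharmonic or identically $-\infty$.

(4) For a compactly supported measure $\mu$, put $U_\mu(z)=\int\log|w-z|\,d\mu(w)$. There is a unique positive measure $\mu_a$ on $\spec(a)$, the Brown measure, with $L(a-z)=U_{\mu_a}(z)$ for all $z$. Its mass is $\tau(1)$. By (2), it is additive over diagonal blocks.
\end{df}

\begin{lem}\label{Lrank}
Let $M$ be as in Definition \ref{Ddet}.

{\rm (1)} If $a$ is invertible and $\|a^{-1}b\|\le1/2$, then $|L(a+b)-L(a)|\le2\|a^{-1}b\|\rk(b)$.

{\rm (2)} If $a_j$ is a diagonal block of a triangular element $a$, then $\nul(a^d)\ge\nul(a_j^d)$ for all $d$.
\end{lem}

\begin{proof}
For (1), put $s=a^{-1}b$, expand $\log(1+s)$, and use $|\tau(s^i)|\le\|s\|^i\rk(b)$. For (2), delete from $a^d$ the rows before the $j$-th and the columns after the $j$-th. This lowers the rank by at most $\tau(1-p_j)$ and leaves only $a_j^d$.
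\end{proof}

\begin{thm}[Theorems 1.1 and 8.1 of \cite{HS2}]\label{THS}
Let $a$ be an element of a ${\rm II}_1$ factor.

{\rm (1)} For each Borel set $E\subset\C$, there is an $a$-invariant projection $p$ such that the Brown measures of $pap$ and $(1-p)a(1-p)$ are the restrictions of $\mu_a$ to $E$ and to $\C\setminus E$.

{\rm (2)} If $\mu_a$ is concentrated on $\overline{D(0,t)}$, then $|a^k|^{1/k}$ converges strongly to an element of norm at most $t$.
\end{thm}

\begin{df}\label{DR}
A unital simple infinite-dimensional \CA\ $A$ is tracially approximately divisible if, for every finite set ${\cal F}\subset A$, $\ep>0$, $s\in A_+\setminus\{0\}$ and $N\in\N$, there is a completely positive contractive order zero map $\varphi:M_N\to A$ with $1-\varphi(1)\lesssim s$ and $\|[\varphi(g),a]\|<\ep$ for all $a\in{\cal F}$ and all contractions $g\in M_N$. This is the formulation of \cite{HO}. For separable $A$, it agrees with the others in use by \cite[Remark 4.5 and Theorem 4.11]{FLL}.

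We say that $A$ has property (R) if the following hold.

(i) $A$ is unital, simple and infinite-dimensional, has real rank zero and stable rank one, and $T(A)\neq\emptyset$.

(ii) If $p,q\in A$ are projections with $\tau(p)<\tau(q)$ for all $\tau\in T(A)$, then $p\lesssim q$.

(iii) Either $A$ has a unique tracial state, or $A$ is tracially approximately divisible.

Every ${\rm II}_1$ factor has property (R). Recall that, under (i), each nonzero projection dominates nonzero projections whose traces are uniformly as small as we please.
\end{df}

\section{Normal matrices and Jensen measures}

The first lemma uses the slowly varying weighted shifts of Berg \cite{Be} and Herrero \cite{He1}.

\begin{lem}\label{Ldisc}
Let $f$ be holomorphic near $\overline\D$, with $f(0)=0$. There are diagonal matrices $d_m$ with diagonal entries in $f(\overline\D)$ such that $\nu(d_m)\to0$ and the normalized eigenvalue distributions of $d_m$ converge weakly to the image under $f$ of the Haar measure of $\T$.
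\end{lem}

\begin{proof}
Let $w_m\in M_{m^2}$ be the weighted shift with weights $\min\{1,j/m,(m^2-j)/m\}$, $1\le j<m^2$. It is a nilpotent contraction, and $\|[w_m^*,w_m]\|\le2/m$. By Lin's theorem on almost normal matrices \cite{L2}, there are normal contractions $n_m$ with $\|n_m-w_m\|\to0$. For the normalized trace, ${\rm tr}(n_m^*n_m)\to1$ and ${\rm tr}(n_m^j)\to0$ for each $j\ge1$. So the distributions of $n_m$ converge to the Haar measure. Now $f(w_m)$ is nilpotent, and the power series of $f$ shows that $\|f(n_m)-f(w_m)\|\to0$. Let $d_m$ be a diagonalization of $f(n_m)$.
\end{proof}

\begin{lem}\label{Lres}
Let $\Omega$ be a bounded domain containing $0$, and let $\dt>0$.

{\rm (1)} There is a diagonal matrix $n$ such that $\nu(n)<\dt$ and $\spec(n)$ is a $\dt$-dense subset of $\Omega$.

{\rm (2)} Let $n$ be any diagonal matrix whose spectrum is a $\dt$-dense subset of $\Omega$. For $z,z'\in\Omega$, there is a permutation matrix $u$ with $\|z\oplus n-u(z'\oplus n)u^*\|<2\dt$.
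\end{lem}

\begin{proof}
(1) Let $\Phi:\D\to\Omega$ be the universal covering, with $\Phi(0)=0$. For $\lm=\Phi(\zeta_0)$, apply Lemma \ref{Ldisc} to $f(\zeta)=\Phi(\zeta_0\zeta)$. Since $f(1)=\lm$, we obtain a diagonal matrix $d$ with $\spec(d)\subset\Omega$, with $\nu(d)<\dt$, and with an eigenvalue in $D(\lm,\dt/2)$. Take the direct sum over a finite $\dt/2$-dense set of points $\lm$.

(2) Since $\Omega$ is connected, there are distinct $\lm_1,\dots,\lm_l\in\spec(n)$ such that consecutive terms of $z,\lm_1,\dots,\lm_l,z'$ differ by less than $2\dt$. Match $(z,\lm_1,\dots,\lm_l)$ with $(\lm_1,\dots,\lm_l,z')$, and fix the other entries.
\end{proof}

\begin{df}\label{Dcone}
Let $K\subset\C$ be compact and connected, with $0\in K$. Let $\rho>0$, and let $I$ be a finite $\rho$-dense subset of $K$. Fix a Borel partition $\{E_\lm\}_{\lm\in I}$ of $K_\rho$ that assigns each point to a nearest point of $I$. Thus $E_\lm\subset D(\lm,2\rho)$.

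A diagonal matrix $d$ with $\spec(d)\subset I$ has a multiplicity vector in $\R^I$. Let ${\cal C}\subset\R^I$ be the convex cone generated by the multiplicity vectors of those $d$ for which $\nu(d)<5\rho$.
\end{df}

The next proposition says that a measure which almost satisfies the determinant conditions, and which has some mass near each point of $I$, gives a vector in $\overline{\cal C}$.

\begin{prop}\label{Pcone}
In the setting of Definition \ref{Dcone}, there are constants $\ep\in(0,\rho/4)$ and $c>0$ with the following property. Let $\mu=\mu_1+\mu_2$ be a probability measure with compact support in $K_{\rho/2}$, where $\mu_1,\mu_2\ge0$, and put $m_\lm=\mu_1(E_\lm)$. Suppose that $\beta\ge0$ and that

{\rm (i)} $U_\mu(z)\ge\log|z|-\beta$ whenever $\dist(z,I)\ge\ep$,

{\rm (ii)} $U_\mu(z)\le\log|z|+\beta$ whenever $z\notin K_{\rho/2}$, and

{\rm (iii)} $c\beta+\|\mu_2\|\le\min_\lm m_\lm$.

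\noindent Then $m=(m_\lm)\in\overline{\cal C}$.
\end{prop}

\begin{proof}
Choose $\ep<\rho/4$ so small that $\overline{D(\lm,2\ep)}\subset E_\lm$ for all $\lm\in I$. Fix $\chi\in C_c^\infty(K_\rho)$ with $0\le\chi\le1$ and $\chi=1$ near $\overline{K_{\rho/2}}$.

We first claim that, for a suitable $c$ depending only on $\chi$, $K$ and $\rho$,
\begin{equation}\label{eJensen}
\int u\,d\mu\ge u(0)-c\beta\osc u
\end{equation}
for every bounded subharmonic function $u$ on $K_\rho$ that is harmonic on the discs $D(\lm,2\ep)$, $\lm\in I$. Put $W(z)=U_\mu(z)-\log|z|+\beta$. As distributions,
\[
\nabla^2(\chi W)=2\pi(\mu-\dt_0)+S,\qquad\text{where}\quad S=2\nabla\chi\cdot\nabla W+W\nabla^2\chi .
\]
Testing against the constant function gives $\int S=0$. Outside $\overline{K_{\rho/2}}$, the function $W$ is harmonic and $0\le W\le2\beta$. By the interior gradient estimate for harmonic functions, $\|S\|_1\le2\pi c\beta$ for some $c$ as claimed. Let $u_t$ be the radial mollification of $u$ at a small scale $t<\ep$. Then $\nabla^2u_t$ is nonnegative, and it vanishes on the discs $D(\lm,\ep)$. Off these discs, $W\ge0$. Hence
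\[
0\le\int\chi W\,\nabla^2u_t=2\pi\Big(\int u_t\,d\mu-u_t(0)\Big)+\int(u_t-u_t(0))S .
\]
Since $u_t$ decreases to $u$ as $t\to0$, this proves \eqref{eJensen}.

Now let $\phi\in\R^I$ be nonnegative on ${\cal C}$. By the separation theorem, it suffices to show that $\phi\cdot m\ge0$. For $z\in K_\rho$ and $\lm\in I$, define
\[
\widetilde\phi(z)=\min\{\phi_{\lm'}:|\lm'-z|<4\rho\},\qquad
\phi^-_\lm=\min\{\phi_{\lm'}:|\lm'-\lm|<2\rho\},
\]
where $\lm'$ runs over $I$. Then $\widetilde\phi$ is upper semicontinuous, and $\widetilde\phi\le\phi_\lm^-$ on $E_\lm$. Since $K$ is connected, a point where $\phi$ is largest can be joined to a point where it is smallest by a chain of distinct points of $I$, with steps less than $2\rho$. Summing along the chain gives
\begin{equation}\label{eosc}
\sum_{\lm\in I}(\phi_\lm-\phi_\lm^-)\ge\osc\phi .
\end{equation}

Poletsky's theorem (\cite{Pol}, see also \cite{BS}) states that the disc envelope of a bounded upper semicontinuous function on a domain is subharmonic. Thus
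\[
u_0(z)=\inf\Big\{\int_\T\widetilde\phi\circ f:\ f \text{ holomorphic near }\overline\D,\ f(\overline\D)\subset K_\rho,\ f(0)=z\Big\}
\]
is subharmonic on $K_\rho$, the integral being taken against the Haar measure. Clearly $\min\phi\le u_0\le\widetilde\phi$.

We check that $u_0(0)\ge0$. Let $f$ be as above with $f(0)=0$, and let $d_j$ be the matrices given by Lemma \ref{Ldisc}. Replace each eigenvalue $z$ of $d_j$ by a point $\lm'$ that attains the minimum in the definition of $\widetilde\phi(z)$. For large $j$, the new matrix is at distance less than $5\rho$ from the nilpotents, so its multiplicity vector lies in ${\cal C}$. Therefore ${\rm tr}(\widetilde\phi(d_j))\ge0$. By upper semicontinuity, $\int_\T\widetilde\phi\circ f\ge0$.

Let $u$ be obtained from $u_0$ by replacing it, on each disc $D(\lm,2\ep)$, by the Poisson integral of its boundary values. Then $u$ is subharmonic, $u(0)\ge0$, $\osc u\le\osc\phi$, and $u\le\phi_\lm^-$ on $E_\lm$. By \eqref{eJensen},
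\[
\int u\,d\mu_1=\|\mu_1\|u(0)+\int(u-u(0))\,d\mu-\int(u-u(0))\,d\mu_2\ge-(c\beta+\|\mu_2\|)\osc\phi .
\]
Together with \eqref{eosc} and (iii), this gives
\[
\phi\cdot m=\sum_\lm m_\lm\phi_\lm^-+\sum_\lm m_\lm(\phi_\lm-\phi_\lm^-)
\ge\int u\,d\mu_1+\big(\min_\lm m_\lm\big)\osc\phi\ge0 .\qedhere
\]
\end{proof}

\section{Absorption of a remainder}

In this section $B$ is an arbitrary unital \CA. We first show that, after adding a Jordan block of small norm, one can cut a slit in the spectrum.

\begin{lem}\label{Lcut}
Let $r\in B$, and let $\Gamma\subset\C$ be a closed set such that $z-r\in GL_0(B)$ for all $z\in\Gamma$. Let $\lm\in\C$ and $\alpha\in\C\setminus\{0\}$ satisfy $\Gamma\cap D(\lm,|\alpha|)=\emptyset$. Suppose that either

{\rm (a)} $E=\{\lm\}$, or

{\rm (b)} $E$ is the segment $[\lm-\alpha,\lm+\alpha]$, and $\lm\pm\alpha\in\Gamma$.

\noindent Then, for every $\ep>0$, there are $N\in\N$ and $r'\in M_{N+1}(B)$ such that $\|r'-r\oplus(\lm+\alpha J_N)\|<\ep$ and $z-r'\in GL_0(M_{N+1}(B))$ for all $z\in\Gamma\cup E$.
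\end{lem}

\begin{proof}
After an affine change of variable, $\lm=0$ and $\alpha=1$. In case (a), put $g(z)=1$. In case (b), join $-1-r$ to $1-r$ by a path in $GL_0(B)$ and take a Bernstein polynomial close to it. In either case we have a polynomial $g(z)=\sum_{j=0}^dg_jz^j$ over $B$ with $g(E)\subset GL_0(B)$. In case (b), we also have $g(\pm1)=\pm1-r$.

Let $\eta>0$ and $N>d$, and index the coordinates by $0,\dots,N$. Let $r'$ be obtained from $r\oplus J_N$ by inserting $\eta$ at the place $(N,0)$ and $-\eta g_j$ at the place $(0,j+1)$, $0\le j\le d$. The norm of this change is at most $\eta(1+\sum_j\|g_j\|)$, whatever $N$ is.

The submatrix of $z-r'$ with rows $1,\dots,N$ and columns $2,\dots,N,0$ is a scalar triangular matrix with diagonal $-1,\dots,-1,-\eta$. Its Schur complement is $\eta^{-1}F(z)$, where
\[
F(z)=z^N(z-r)+\eta^2g(z).
\]
Elementary matrices and invertible scalar matrices lie in $GL_0$. So it is enough to arrange that $F(z)\in GL_0(B)$ on $\Gamma\cup E$.

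On $\Gamma$ we have $|z|\ge1$, so $\|z^{-N}g(z)\|\le\sum_j\|g_j\|$. The resolvent of $r$ is also bounded there. Hence we can fix $\eta$, independently of $N$, such that $\|r'-r\oplus J_N\|<\ep$ and
\[
F(z)=z^N(z-r)\big(1+\eta^2(z-r)^{-1}z^{-N}g(z)\big)\in GL_0(B)\quad\text{for all }z\in\Gamma .
\]
In case (a), $F(0)=\eta^2$, and we are done.

In case (b), take $N$ even. For $z\in[-1,1]$, put $s(z)=g(z)^{-1}(z-r)-1$. Then
\[
F(z)=g(z)\big(z^N+\eta^2+z^Ns(z)\big).
\]
Since $s(\pm1)=0$, there is $\theta<1$ such that $\|s(z)\|\le1/2$ for $\theta\le|z|\le1$. For these $z$ we have $\|z^Ns(z)\|<z^N+\eta^2$. For $|z|\le\theta$, the same inequality holds once $N$ is large. Thus $F(z)\in GL_0(B)$ on $[-1,1]$.
\end{proof}

\begin{prop}\label{Pabs}
Let $\Omega$ be a bounded domain containing $0$, and let $\sigma>0$. Let $n\in M_k$ be a diagonal matrix such that $\nu(n)<\sigma$ and $\spec(n)$ is a $\sigma$-dense subset of $\Omega$. Suppose that $r\in B$ and $z-r\in GL_0(B)$ for all $z\notin\Omega$. Then there are $N\in\N$ and $Y\in M_{1+kN}(B)$ such that
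\[
\|r\oplus n^{(N)}-Y\|\le9\sigma\qquad\text{and}\qquad\spr(Y)<\sigma .
\]
\end{prop}

\begin{proof}
{\em Step 1: cutting along a grid.} Fix a square grid of mesh $\sigma$. Let $\Gamma$ be the union of $\C\setminus\Omega_\sigma$ with all vertices and closed edges that do not meet $\Omega$. We enlarge $\Gamma$ by finitely many applications of Lemma \ref{Lcut}, each with $|\alpha|=\sigma/2$, replacing $B$ by a matrix algebra each time. First use case (a) for each vertex in $\Omega$. Then use case (b) for each edge that meets $\Omega$.

The hypothesis on $\Gamma$ holds at every stage. Indeed, all the open discs involved lie in $\Omega_\sigma$. The disc about a vertex meets the grid only in the four edges at that vertex, and contains no other vertex. The disc whose diameter is an edge meets the grid only in the interior of that edge.

Make the sum of the errors less than $\sigma/2$, and recall that $\|\alpha J_N\|\le\sigma/2$. We obtain a matrix algebra $B_1$ over $B$, an element $r_1\in B_1$, and a scalar diagonal matrix $d_1$ with spectrum in $\Omega_\sigma$, such that $\|r_1-r\oplus d_1\|<\sigma$. Moreover, $\spec(r_1)$ lies in $\Omega_\sigma$ and misses the grid.

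{\em Step 2: a similarity.} Let $z_i\in\Omega_{2\sigma}$ be the centers of the finitely many open squares that meet $\spec(r_1)$, and let $P_i$ be the corresponding Riesz idempotents. The element $w=r_1-\sum_iz_iP_i$ commutes with each $P_i$, and $\spr(w)<\sigma$. Choose $\sigma_1$ with $\spr(w)<\sigma_1<\sigma$. Following Rota \cite{Ro}, put
\[
h=\sum_i\sum_{j\ge0}\sigma_1^{-2j}P_i^*w^{*j}w^jP_i,\qquad s=h^{1/2}.
\]
Then $h$ is invertible, $hP_i=P_i^*h$ and $w^*hw\le\sigma_1^2h$. So the $Q_i=sP_is^{-1}$ are projections with sum $1$. They commute with $w'=sws^{-1}$, and
\[
\|w'\|<\sigma,\qquad sr_1s^{-1}=\sum_iz_iQ_i+w' .
\]

{\em Step 3: removing the points $z_i$.} Let $\dt>0$. Apply both parts of Lemma \ref{Lres} to $\Omega_{2\sigma}$, with $z'=0$ in part (2). We obtain a diagonal matrix $d_2\in M_l$ with spectrum in $\Omega_{2\sigma}$, and nilpotents $b_i\in M_{l+1}$ with $\|z_i\oplus d_2-b_i\|<3\dt$. In $M_{l+1}(B_1)$, put
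\[
Y_0=\sum_ib_i\otimes Q_i+1\otimes w' .
\]
The first sum is nilpotent and commutes with $1\otimes w'$. Hence $\spr(Y_0)<\sigma$. Also, $Y_0$ is within $3\dt$ of $sr_1s^{-1}\oplus(d_2\otimes1+1\otimes w')$. Conjugate by $s^{-1}\oplus1$. Since $s$ does not depend on $\dt$, we may take $\dt$ so small that the conjugate of $Y_0$ is within $2\sigma$ of $r_1\oplus(d_2\otimes1_{B_1})$.

We have thus found a scalar diagonal matrix $d$, with spectrum in $\Omega_{2\sigma}$, such that $r\oplus d$ is within $3\sigma$ of an element of spectral radius less than $\sigma$. Adding zeros to $d$, we may assume that its size is $kN_1$ for some $N_1$.

{\em Step 4: replacing $d$ by copies of $n$.} The set $\spec(n)$ is $3\sigma$-dense in $\Omega_{2\sigma}$. Apply Lemma \ref{Lres}(2) once for each diagonal entry of $d$, with a new copy of $n$ each time. It follows that $n^{(N_1)}\oplus n^{(kN_1)}$ is within $6\sigma$ of a permutation conjugate of $d\oplus n^{(kN_1)}$. Since $\nu(n)<\sigma$, the proposition holds with $N=(k+1)N_1$.
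\end{proof}

\section{Nilpotence on a tracially large part}

The next lemma is a localized form of the fact that an operator of small spectral radius is close to a nilpotent (cf.\ \cite{AS}).

\begin{lem}\label{Lflag}
Let $B$ be a unital \CA\ of real rank zero and stable rank one. Let $a\in B$, $R>0$ and $k\in\N$. There are $a'\in B$ and a projection $q\in B$ such that $\|a'-a\|\le9R$, $a'$ is nilpotent on $1-q$, and, for every trace $\tau$,
\[
\tau(q)\le\rk\big((|a^k|-R^k/4)_+\big).
\]
If $\|a^k\|\le R^k/4$, then $q=0$. In particular, $\spr(a)<R$ implies $\nu(a)\le9R$.
\end{lem}

\begin{proof}
By scaling, assume that $R=1$. Choose an invertible $b$ with $\|b-a\|\le1$ and $\|b^k-a^k\|<1/4$. Put $G=\sum_{j=1}^kb^{-j}(b^{-j})^*$, so that $bGb^*\le1+G$. Since $G$ is invertible, there is $H$ with finite spectrum such that $G\le H\le2G$. Then $bHb^*\le2(1+H)$.

Let $q=p_{-1}$ be the spectral projection of $H$ for $[0,1)$. For $j\ge0$, let $p_j$ be the one for $[4^j,4^{j+1})$. For $i\ge-1$ and $j\ge0$,
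\[
\|p_ibp_j\|^2\le4^{-j}\|p_ibHb^*p_i\|\le2\cdot4^{-j}(1+4^{i+1})\le4^{i-j+2}.
\]
Put $a'=b-\sum_{j\ge0}\sum_{i=-1}^jp_ibp_j$. Summing along the diagonals $j-i=l$ gives $\|a'-b\|\le\sum_{l\ge0}2^{2-l}=8$. For $j\ge0$ we have $a'p_j=\sum_{i>j}p_ibp_j$. Hence $a'$ is nilpotent on $1-q$.

It remains to estimate $q$. Since $qGq\le q$, the element $w=qb^{-k}$ is a contraction, and $wb^k=q$. Let $f$ be $0$ on $[0,1/4]$, $1$ on $[1/2,\infty)$, and linear in between. Put $a_0=a^kf(|a^k|)$. Then $\|a_0-b^k\|<3/4$, so $wa_0q$ is invertible in $qBq$. Therefore $\tau(q)\le\rk(a_0)\le\rk((|a^k|-1/4)_+)$. If $\|a^k\|\le1/4$, then $a_0=0$, and so $q=0$.
\end{proof}

\begin{prop}\label{Pfactor}
Use the notation of Definition \ref{Dcone}. Let $M$ be a ${\rm II}_1$ factor with a finite trace $\tau$, and let $y\in M$ have spectrum in $K_\rho$. Suppose that the vector $m=(\mu_y(E_\lm))_{\lm\in I}$ has strictly positive coordinates and lies in $\overline{\cal C}$. Then, for every $\dt\in(0,1/3)$, there are $y'\in M$ and $d\in\N$ with $\|y'-y\|\le32\rho$ and $\rk((y')^d)\le3\dt\,\tau(1)$.
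\end{prop}

\begin{proof}
By repeated use of Theorem \ref{THS}(1), $y$ is triangular with diagonal blocks $y_\lm$, $\lm\in I$, where $y_\lm$ lies in a corner of trace $m_\lm$ and has Brown measure concentrated on $E_\lm\subset D(\lm,2\rho)$. By Theorem \ref{THS}(2), the rank of $(|(y_\lm-\lm)^k|-(3\rho)^k/4)_+$ tends to $0$ as $k\to\infty$. Apply Lemma \ref{Lflag} to each $y_\lm-\lm$, with $R=3\rho$ and $k$ large, and then use Lemma \ref{Lrank}(2). We obtain $y_0\in M$ and $d_0\in\N$ such that $\|y_0-y\|\le27\rho$ and $\nul((y_0-\lm)^{d_0})\ge(1-\dt)m_\lm$ for all $\lm$.

Since $m\in\overline{\cal C}$ is strictly positive, there is $m'\in{\cal C}$ with $(1-2\dt)m\le m'\le(1-\dt)m$ in each coordinate. Thus
\begin{equation}\label{enul}
\nul((y_0-\lm)^{d_0})\ge m'_\lm\quad\text{for all }\lm\in I .
\end{equation}
Write $|m'|=\sum_\lm m'_\lm$, and choose $t\in(0,1)$ with $t|m'|\le m'_\lm/d_0$ for all $\lm$.

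By \eqref{enul}, the kernel of $y_0-\lm$ has trace at least $m'_\lm/d_0\ge t|m'|$. Hence we can choose, one at a time, mutually orthogonal projections $g_\lm$ with $(y_0-\lm)g_\lm=0$ and $\tau(g_\lm)=tm'_\lm$. The projection $g=\sum g_\lm$ is $y_0$-invariant, and $y_0g=\sum\lm g_\lm$ is normal. Since $tm'\in{\cal C}$ and $M$ is a ${\rm II}_1$ factor, this block is a finite direct sum of copies of diagonal matrices $d'$ with $\nu(d')<5\rho$. So it lies within $5\rho$ of $\Nil(gMg)$.

Put $y_1=(1-g)y_0(1-g)$, and let $e_\lm$ be the kernel projection of $(y_0-\lm)^{d_0}$. The range of $(1-g)e_\lm$ is annihilated by $(y_1-\lm)^{d_0}$. Its trace is $\tau(e_\lm)-\tau(e_\lm\wedge g)$, and $e_\lm\wedge g=g_\lm$. Therefore \eqref{enul} holds for $y_1$ in $(1-g)M(1-g)$, with $(1-t)m'$ in place of $m'$. We may now repeat the construction with the same $t$.

After $j$ steps we have a $y_0$-invariant projection of trace $(1-(1-t)^j)|m'|$, on which $y_0$ is triangular with diagonal blocks within $5\rho$ of nilpotents. Replace these blocks by the nilpotents and call the result $y'$. For large $j$, this $y'$ is nilpotent on a projection of trace at least $(1-3\dt)\tau(1)$.
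\end{proof}

To apply Proposition \ref{Pcone}, we need Brown mass near every point of $I$. We will create it by turning approximate eigenvectors into exact ones. This may lower the determinant, and the next lemma recovers almost all of the loss. The idea of stabilizing a determinant by a free perturbation comes from \cite{Sn} and \cite{HS2}.

\begin{lem}\label{Lfree}
Let $N\subset M$ be von Neumann algebras with the same unit and a faithful normal tracial state $\tau$. Let $e\in N$ be a nonzero projection, and let $v\in eMe$ be a Haar unitary that is $*$-free from $eNe$ for the normalized trace. Let $X\in(1-e)N(1-e)$, $b\in(1-e)Ne$ and $g\in eN(1-e)$. Then, for every contraction $W\in eNe$ and every $\kappa\ge1$, in the corner given by $1-e$ we have
\[
L(X+bWg)\le L(X+\kappa\,bvg)+2\kappa^{-1/2}\tau(e).
\]
\end{lem}

\begin{proof}
We first reduce to invertible $X$. By polar decomposition, there are invertible $Y_j\to X+bWg$ with $L(Y_j)\ge L(X+bWg)$. Choose an invertible $X_j$ within $1/j$ of $Y_j-bWg$ such that $L(X_j+bWg)\ge L(Y_j)-1/j$. Then $X_j\to X$. By upper semicontinuity, the inequality for the $X_j$ implies the inequality for $X$.

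Let $X$ be invertible, and put $H=gX^{-1}b\in eNe$. For $Z\in eMe$, the two Schur complements of $\left(\begin{smallmatrix}X&b\\-Zg&e\end{smallmatrix}\right)$ give $L(X+bZg)=L(X)+L(e+ZH)$. So we may work in $eMe$, with the normalized trace, and we must prove that
\begin{equation}\label{efree}
L(1+WH)\le L(1+\kappa vH)+2\kappa^{-1/2}.
\end{equation}

Let $p$ be the spectral projection of $|H|^2$ for $[0,1/\kappa]$. Put $t=\tau(1-p)$ and $\ell=\tau((1-p)\log|H|)$. We have $|1+WH|^2\le(1+\kappa^{-1/2})(1+\kappa^{1/2}|H|^2)$. The last factor is at most $1+\kappa^{-1/2}$ on $p$, and at most $2\kappa|H|^2$ on $1-p$. Hence
\begin{equation}\label{eup}
L(1+WH)\le\kappa^{-1/2}+\ell+\tfrac t2\log(2\kappa).
\end{equation}

Write $H=w|H|$ with $w$ a unitary of $eNe$, and put $a=\kappa|H|$ and $v_1=(vw)^*$. Then $v_1$ is again a Haar unitary free from $eNe$, and $L(1+\kappa vH)=L(a+v_1)$. Consider the subharmonic function
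\[
G(\zeta)=L\big(a(1-p)+v_1p+\zeta(ap+v_1(1-p))\big).
\]
For $|\zeta|=1$, the element in the brackets is $(a+v_1u_\zeta)(1-p+\zeta p)$, where $u_\zeta=\bar\zeta p+\zeta(1-p)$. The unitaries $v_1u_\zeta$ and $v_1$ have the same joint $*$-distribution with $eNe$. So $G=L(a+v_1)$ on $\T$. The element defining $G(0)$ is triangular with respect to $(1-p,p)$, and therefore
\[
L(a+v_1)\ge G(0)=t\log\kappa+\ell+L(pv_1p).
\]

Let $h(t)=-t\log t-(1-t)\log(1-t)$. We have $L(pv_1p)=-h(t)/2$. This is clear if $t$ is $0$ or $1$. Otherwise, the formula for the Brown measure of an $R$-diagonal element \cite[Theorem 4.4]{HL} shows that $\mu_{v_1p}$ has an atom of mass $t$ at $0$ and gives mass $ts^2/(1-s^2)$ to $\{0<|z|\le s\}$, for $s^2\le1-t$. Deleting the atom leaves $\mu_{pv_1p}$, and integrating $\log|z|$ gives the stated value.

Combining these facts with \eqref{eup}, we obtain
\[
L(1+WH)-L(1+\kappa vH)\le\kappa^{-1/2}+\tfrac12\big(h(t)-t\log(\kappa/2)\big)\le\kappa^{-1/2}+\tfrac12\log(1+2/\kappa),
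\]
where the last step maximizes over $t\in[0,1]$. This implies \eqref{efree}.
\end{proof}

\begin{lem}\label{Lextract}
Let $A$ have property {\rm (R)}. Let $x\in A$, $\lm_1,\dots,\lm_l\in\spec(x)$ and $\eta>0$. There are mutually orthogonal and mutually equivalent nonzero projections $e_1,\dots,e_l$, with sum $e\ne1$, such that $\|ex-\sum_j\lm_je_j\|<\eta$.
\end{lem}

\begin{proof}
Since $A$ is finite, $(x-\lm_j)(x-\lm_j)^*$ is not invertible. By real rank zero, there is a nonzero projection $P_j$ with $\|P_j(x-\lm_j)\|<\eta/2l$. Fix $\tau\in T(A)$, and put $t=\min_j\tau(P_j)>0$.

We construct orthogonal nonzero projections $e_j$ with $\tau(e_j)<t/l$ and $\|e_j(x-\lm_j)\|<\eta/l$. Suppose that $e_1,\dots,e_{j-1}$ have been chosen, and let $e'$ be their sum. The rank of $P_je'P_j$ is less than $\tau(P_j)$, so this element is not invertible in $P_jAP_j$. Hence there is a nonzero projection $P\le P_j$ with $\tau(P)<t/l$ and with $\|Pe'\|$ as small as we wish. A small perturbation of $P$ gives $e_j\le1-e'$.

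Finally, pass to mutually equivalent nonzero subprojections of the $e_j$.
\end{proof}

\begin{prop}\label{Ptracial}
Let $A$ have property {\rm (R)}, and let $x\in A$. Suppose that $K=\spec(x)$ is connected and contains $0$. Suppose also that $\Delta_\tau(x-z)\ge|z|$ for all $\tau\in T(A)$ and $z\in\C$, with equality for $z\notin K$. Let $\rho>0$, and let $n={\rm diag}(\lm_1,\dots,\lm_k)$, where $I=\spec(n)$ is a $\rho$-dense subset of $K$.

Then there are nonzero matrix units $\{f_{il}\}_{i,l=1}^k$ in $A$ such that, with $f=\sum_if_{ii}$ and $p=1-f$, the following hold.

{\rm (1)} $\|fx-\sum_i\lm_if_{ii}\|<\rho$.

{\rm (2)} For every $\dt>0$, there are $y\in pAp$ and a projection $q\le p$ such that $\|y-pxp\|<34\rho$, $y$ is nilpotent on $p-q$, and $\tau(q)<\dt$ for all $\tau\in T(A)$.
\end{prop}

\begin{proof}
Let $\ep$ and $c$ be given by Proposition \ref{Pcone}. Put
\[
\beta_0=\frac1{4kc},\qquad R_0=\sup_{z\notin K_{\rho/2}}\|(x-z)^{-1}\| .
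\]
Choose $\kappa\ge1$ with $2\kappa^{-1/2}\le\beta_0/2$. Then choose $\eta>0$ so small that, with $\eta'=\eta(1+2\kappa\|x\|/\ep)$,
\[
\eta\le\ep/2,\qquad2\eta/\ep\le\beta_0/2,\qquad\eta'<\rho,\qquad R_0\eta'\le\min\{1/2,\beta_0/4\}.
\]
Apply Lemma \ref{Lextract} to the $4k^2$ diagonal entries of $n^{(4k)}$. This gives a projection $e$ and a copy $n_0\in eAe$ of $n^{(4k)}$ with $\|ex-n_0\|<\eta$. Let $\{f_{il}\}$ be matrix units for the last copy of $n$. Then (1) holds.

Let ${\cal Q}$ be the set of projections $q\le p$ for which some $y\in pAp$ with $\|y-pxp\|<34\rho$ is nilpotent on $p-q$. For $\tau\in T(A)$, put $\psi(\tau)=\inf\{\tau(q):q\in{\cal Q}\}$, with $\inf\emptyset=1$. Note that $p\in{\cal Q}$.

{\em Step 1: returning to $A$.} Fix $\theta<34\rho$ and $d\in\N$, and put $R=(34\rho-\theta)/10$. Choose a continuous $F:[0,\infty)\to[0,1]$ with $F(0)=0$ and $F=1$ on $[R^d/4,\infty)$. By Lemma \ref{Lflag}, for each $y\in pAp$ with $\|y-pxp\|\le\theta$, there is $q\in{\cal Q}$ such that
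\begin{equation}\label{etransfer}
\tau(q)\le\tau(F(|y^d|))\quad\text{for all }\tau\in T(A).
\end{equation}
Now let $M=\pi_\tau(A)''$, and let $M^\omega$ be its tracial ultrapower. Apply the Kaplansky density theorem to $y-pxp$, or to a sequence representing it. Since $\tau(F(|y^d|))\le\rk(y^d)$, we obtain
\begin{equation}\label{epsi}
\psi(\tau)\le\rk(y^d)\quad\text{for all }y\in pM^\omega p\text{ with }\|y-pxp\|<34\rho\text{ and all }d .
\end{equation}

{\em Step 2: $\psi$ vanishes at extreme traces.} Let $\tau$ be extreme, so that $M$ is a ${\rm II}_1$ factor. Choose a ${\rm II}_1$ subfactor $N\subset M$ with separable predual that contains $x$, $e$ and $n_0$. By Popa's theorem \cite{Po}, there is a Haar unitary $v\in eM^\omega e$ that is $*$-free from $eNe$. Put $\gamma=\tau(e)$. With respect to $(1-e,e)$, write $x$ as follows, and define $y$:
\[
x=\begin{pmatrix}x_1&b\\g&x_2\end{pmatrix},\qquad
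y=\begin{pmatrix}y_1&b\\0&n_0\end{pmatrix},\qquad
y_1=x_1+\frac{2\kappa}{\ep}\,bvg .
\]
Since $\|g\|<\eta$ and $\|ex-n_0\|<\eta$, we have $\|y-x\|\le\eta'$ and $\rk(y-x)\le2\gamma$. It follows that $\spec(y)\subset K_{\rho/2}$. By Lemma \ref{Lrank}(1), for $z\notin K_{\rho/2}$,
\begin{equation}\label{eout}
L(y-z)\le L(x-z)+4R_0\eta'\gamma\le\log|z|+\beta_0\gamma .
\end{equation}

Next let $\dist(z,I)\ge\ep$. Since $\|x_2-n_0\|<\eta$, the element $x_2-z$ is invertible in $eNe$, with inverse of norm at most $2/\ep$. Take a Schur complement, and then apply Lemma \ref{Lrank}(1) and Lemma \ref{Lfree}, the latter with $2b/\ep$ in place of $b$. This gives
\begin{align}
\log|z|\le L(x-z)&=L(x_2-z)+L\big(x_1-z-b(x_2-z)^{-1}g\big)\nonumber\\
&\le L(n_0-z)+2\eta\gamma/\ep+L(y_1-z)+2\kappa^{-1/2}\gamma\nonumber\\
&\le L(y-z)+\beta_0\gamma .\label{ein}
\end{align}

The element $y$ is triangular with respect to $(p,f)$. Hence $\mu_y=\mu_1+\mu_2$, where $\mu_1=\mu_{pyp}$ and $\|\mu_2\|=\tau(f)=\gamma/4k$. The element $pyp$ is in turn triangular, with $n_0(e-f)$ as a diagonal block. So, for each $\lm\in I$,
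\[
\mu_1(E_\lm)\ge\frac{(4k-1)\gamma}{4k^2}\ge\frac\gamma{2k}=c\beta_0\gamma+\|\mu_2\| .
\]
In view of \eqref{eout} and \eqref{ein}, Proposition \ref{Pcone} applies with $\beta=\beta_0\gamma$. Thus $pyp\in pM^\omega p$ satisfies the hypotheses of Proposition \ref{Pfactor}. As $\|pyp-pxp\|<\rho$, that proposition and \eqref{epsi} give $\psi(\tau)=0$.

If $A$ has a unique trace, the proof is complete. We assume from now on that $A$ is tracially approximately divisible.

{\em Step 3: $\psi$ vanishes everywhere.} The function $\psi$ is upper semicontinuous. We show that it is convex. Let $\tau=t\tau_1+(1-t)\tau_2$, where $0<t<1$. Let $q_1,q_2\in{\cal Q}$, with corresponding elements $y_1,y_2\in pAp$. Both $\tau_i$ extend to normal traces on $M=\pi_\tau(A)''$, so they factor through the center-valued trace $E$ of $M$. Choose a central projection $z$ such that $q=zq_1+(1-z)q_2$ satisfies $E(q)\le E(q_i)$ for $i=1,2$. The element $zy_1+(1-z)y_2$ is nilpotent on $p-q$. By \eqref{epsi},
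\[
\psi(\tau)\le\tau(q)\le t\tau_1(q_1)+(1-t)\tau_2(q_2).
\]
So $\psi$ is convex. By Bauer's maximum principle and Step 2, $\psi=0$ on $T(A)$.

{\em Step 4: all traces at once.} Let $\dt>0$. By Step 3 and the Hahn--Banach theorem, some convex combination of the functions $\tau\mapsto\tau(q)$, $q\in{\cal Q}$, is less than $\dt$ on all of $T(A)$. Taking rational weights and allowing repetitions, we find $q_1,\dots,q_N\in{\cal Q}$ with
\[
\frac1N\sum_{j=1}^N\tau(q_j)<\dt\quad\text{for all }\tau\in T(A).
\]
Let $y_j$ be the corresponding elements. Choose $d$ with $y_j^d(p-q_j)=0$ for all $j$, put $\theta=\max_j\|y_j-pxp\|$, and let $F$ be as in Step 1. We patch the $y_j$ together by a method of \cite{CETWW}.

There are completely positive contractive order zero maps $\varphi_l:M_N\to A$ that asymptotically commute with $p,pxp,y_1,\dots,y_N$ and satisfy $\sup_\tau\tau(1-\varphi_l(1))\to0$. Let $\{e_{ij}\}$ be the matrix units of $M_N$, and put
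\[
y^{(l)}=pxp+\sum_{j=1}^Np\,\varphi_l(e_{jj})^{1/2}(y_j-pxp)\varphi_l(e_{jj})^{1/2}p .
\]
By orthogonality, $\|y^{(l)}-pxp\|\le\theta$. Let $I_T$ be the ideal of those $\{a_l\}\in l^\infty(A)$ with $\sup_\tau\tau(a_l^*a_l)\to0$ (cf.\ \cite[Proposition 3.8]{FLL}). In $l^\infty(A)/I_T$, the maps $\varphi_l$ define a unital homomorphism $\varphi$ of $M_N$ whose range commutes with $p$, $pxp$ and the $y_j$. The sequence $\{y^{(l)}\}$ represents $y=\sum_j\varphi(e_{jj})y_j$. So every tracial state $\tau'$ of the quotient satisfies
\[
\tau'(F(|y^d|))=\frac1N\sum_j\tau'(F(|y_j^d|))\le\frac1N\sum_j\tau'(q_j)<\dt .
\]
Applying this to ultralimits of sequences in $T(A)$, we see that, for large $l$, we have $\tau(F(|(y^{(l)})^d|))<\dt$ for all $\tau\in T(A)$. Now (2) follows from \eqref{etransfer}.
\end{proof}

\section{The closure of the nilpotents}

\begin{lem}\label{Lconn}
Let $\tau$ be a faithful tracial state on a unital \CA\ $A$, and let $x\in A$. If $\Delta_\tau(x-z)=|z|$ for all $z\notin\spec(x)$, then $\spec(x)$ is connected and contains $0$.
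\end{lem}

\begin{proof}
An invertible element has positive determinant, so $0\in\spec(x)$. Suppose that $K_1$ is a nonempty relatively clopen subset of $\spec(x)$ with $0\notin K_1$. The range projection of its Riesz idempotent is nonzero and $x$-invariant, and the corresponding diagonal block has spectrum in $K_1$. Hence $\mu_x(K_1)>0$.

Choose $\chi\in C_c^\infty(\C)$ equal to $1$ near $K_1$ and to $0$ near $\spec(x)\setminus K_1$. Since $\nabla^2\chi$ is supported off the spectrum,
\[
2\pi\mu_x(K_1)=\int U_{\mu_x}\nabla^2\chi=\int\log|z|\,\nabla^2\chi=2\pi\chi(0)=0 .
\]
This is a contradiction.
\end{proof}

\begin{thm}\label{Tmain}
Let $A$ be a \CA\ with property {\rm (R)}, and let $x\in A$. Then $x$ is a norm limit of nilpotent elements of $A$ if and only if the following three conditions hold.

{\rm (1)} $\Delta_\tau(x-z)\ge|z|$ for all $\tau\in T(A)$ and all $z\in\C$.

{\rm (2)} $\Delta_\tau(x-z)=|z|$ for all $\tau\in T(A)$ and all $z\notin\spec(x)$.

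{\rm (3)} $x-z\in GL_0(A)$ for all $z\notin\spec(x)$.
\end{thm}

\begin{proof}
If $w$ is nilpotent, then $\Delta_\tau(w-z)=|z|$ for all $z$, and $w-z\in GL_0(A)$ for $z\ne0$. The determinant is upper semicontinuous, and it is continuous at invertible elements. The group $GL_0(A)$ is closed in the open set of invertible elements. So the three conditions are necessary.

Assume now that they hold, and let $\sigma>0$. We will show that $\nu(x)\le36\sigma$.

By Lemma \ref{Lconn}, $K=\spec(x)$ is connected and contains $0$. Put $\Omega=K_{\sigma/2}$. Choose $0<\rho<\sigma/2$ such that
\begin{equation}\label{eres}
\|(x-z)^{-1}\|\le\frac1{72\rho}\quad\text{for all }z\notin\Omega .
\end{equation}
Apply Lemma \ref{Lres}(1) to $K_{\rho/2}$ with $\dt=\rho/2$, and move each eigenvalue to a nearest point of $K$. We obtain $n={\rm diag}(\lm_1,\dots,\lm_k)$ such that $\nu(n)<\rho$ and $\spec(n)$ is a $\rho$-dense subset of $K$. Then $n$ satisfies the hypotheses of Proposition \ref{Pabs} for $\Omega$ and $\sigma$.

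Let $\{f_{il}\}$, $f$ and $p$ be given by Proposition \ref{Ptracial}, and put $h=\sum_i\lm_if_{ii}$. That proposition also gives $y_j\in pAp$ and projections $q_j\le p$, $j\in\N$, such that $y_j$ is nilpotent on $p-q_j$ and $\sup_\tau\tau(q_j)\to0$. The elements
\[
x_j=y_j+pxf+h
\]
are triangular with respect to $(p-q_j,q_j,f)$, and $\|x_j-x\|<35\rho$.

{\em Separating the remainder from the reserved corner.} Put $b_j=q_jx_jf$ and
\[
c_j=\sum_if_{1i}b_j^*b_jf_{i1}\in f_{11}Af_{11}.
\]
By real rank zero, there is a projection $g_j\in\overline{c_jAc_j}$ with $\|(f_{11}-g_j)c_j(f_{11}-g_j)\|<(\rho/k)^2$. For every trace, $\tau(g_j)\le\rk(c_j)\le k\tau(q_j)$. The projection $f_j'=\sum_if_{i1}g_jf_{1i}$ commutes with all $f_{il}$, and $\|b_j(f-f_j')\|<\rho$. Put
\[
x_j'=x_j-b_j(f-f_j'),\qquad Q_j=q_j+f_j',\qquad r_j=Q_jx_j'Q_j .
\]
Then $\|x_j'-x\|<36\rho$ and $\sup_\tau\tau(Q_j)\to0$. With respect to $(p-q_j,Q_j,f-f_j')$,
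\begin{equation}\label{eform}
x_j'=\begin{pmatrix}w_j&*&*\\0&r_j&0\\0&0&h(f-f_j')\end{pmatrix},
\end{equation}
where $w_j$ is nilpotent. If some $Q_j$ is zero, then $\nu(x)<37\rho$ and we are done. So assume that all $Q_j$ are nonzero.

{\em The index of the remainder.} Let $z\notin\Omega$. By (3) and \eqref{eres}, $x_j'-z\in GL_0(A)$ and $\|(x_j'-z)^{-1}\|\le1/(36\rho)$. Hence $r_j-z$ is invertible in $Q_jAQ_j$, with the same bound on its inverse. The other two diagonal blocks of $x_j'-z$ have finite spectrum, so their $K_1$-classes vanish. Since $Q_j$ is full, the class of $r_j-z$ in $K_1(Q_jAQ_j)$ is zero. By stable rank one, $r_j-z\in GL_0(Q_jAQ_j)$ \cite[Theorem 2.10]{Ri}.

In a \CA\ of real rank zero, every unitary in the identity component is a limit of unitaries with finite spectrum \cite{L1}. It is therefore a product of two exponentials of skew-adjoint elements of norm at most $\pi$. By polar decomposition, $r_j-z$ is a product of three exponentials, with exponents bounded independently of $j$. Consequently, in $B=\prod_jQ_jAQ_j$, the element $r=\{r_j\}$ satisfies
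\[
z-r\in GL_0(B)\quad\text{for all }z\notin\Omega .
\]

{\em Absorption.} Apply Proposition \ref{Pabs} to $r$, and pass to coordinates. We obtain one integer $N$ such that, for every $j$, the element $r_j\oplus n^{(N)}$ of $M_{1+kN}(Q_jAQ_j)$ is within $9\sigma$ of an element of spectral radius less than $\sigma$.

Since $\min_\tau\tau(f_{11})>0$, we may fix $j$ so large that $N\tau(Q_j)<\tau(f_{11}-g_j)$ for all $\tau\in T(A)$. By comparison, $f_{11}-g_j$ dominates $N$ mutually orthogonal projections equivalent to $Q_j$. Transport them by the matrix units $f_{i1}$. The lower right $2\times2$ part of \eqref{eform} then becomes the direct sum of a copy of $r_j\oplus n^{(N)}$ and an amplification of $n$. The second summand is within $\rho$ of a nilpotent.

It follows that $x_j'$ is within $9\sigma$ of a triangular element of spectral radius less than $\sigma$. By Lemma \ref{Lflag}, the latter is within $9\sigma$ of $\Nil(A)$. Thus $\nu(x)\le36\rho+18\sigma\le36\sigma$.
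\end{proof}

\begin{cor}\label{Cfactor}
An element $x$ of a ${\rm II}_1$ factor is a norm limit of nilpotent elements of the factor if and only if $\Delta(x-z)\ge|z|$ for all $z\in\C$, with equality for all $z\notin\spec(x)$.
\end{cor}

\begin{proof}
A ${\rm II}_1$ factor has property (R), and its invertible group is connected.
\end{proof}

\begin{cor}\label{Ctad}
Let $A$ be a finite unital separable simple infinite-dimensional \CA\ of real rank zero that is tracially approximately divisible. Suppose that every $2$-quasitrace on $A$ is a trace, as is the case when $A$ is exact. Then the norm closure of $\Nil(A)$ is described by conditions {\rm (1)--(3)} of Theorem \ref{Tmain}.
\end{cor}

\begin{proof}
By \cite[Theorem 5.2 and Corollary 6.5]{FLL}, $A$ has strict comparison and stable rank one. In particular it is stably finite, so it has a normalized $2$-quasitrace \cite{BH}. Hence $A$ has property (R). The assertion about exact algebras is Haagerup's theorem \cite{Ha}.
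\end{proof}

\section{Examples}

\begin{exm}
Corollary \ref{Ctad} applies to every finite unital separable simple exact ${\cal Z}$-stable \CA\ of real rank zero, since these algebras are tracially approximately divisible (see \cite{HO} and \cite{FLL}). This class contains the irrational rotation algebras and all unital simple infinite-dimensional AF algebras. In the AF case, condition (3) of Theorem \ref{Tmain} is automatic. The corollary also applies to the exact algebras of tracial rank zero in \cite[Example 6.10]{FLL}, which are not ${\cal Z}$-stable.
\end{exm}

\begin{exm}
Let $x$ be an element of a ${\rm II}_1$ factor with Brown measure $\dt_0$. Then $\Delta(x-z)=|z|$ for all $z$, so $x$ is a norm limit of nilpotents. Such an element need not be quasinilpotent. For instance, a copy of $\bigoplus_NJ_N$ has Brown measure $\dt_0$ and spectrum $\overline\D$.

More generally, suppose that $\spec(x)$ is a closed disc centered at $0$ and that $\mu_x$ is rotation invariant. Then
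\[
L(x-z)=\int\log\max\{|w|,|z|\}\,d\mu_x(w),
\]
and Corollary \ref{Cfactor} again shows that $x$ is a limit of nilpotents. A circular element is an example \cite{HL}.
\end{exm}

\begin{exm}
Let $x$ be a normal element of a ${\rm II}_1$ factor, with spectral distribution $\mu$. By Corollary \ref{Cfactor}, $x$ is a limit of nilpotents if and only if
\[
\int\log|w-z|\,d\mu(w)\ge\log|z|\quad\text{for all }z\in\C,
\]
with equality off the support of $\mu$.

This is strictly stronger than asking that the spectrum be connected and contain $0$, and that $\tau(f(x))=f(0)$ for every $f$ holomorphic near the spectrum. To see this, write $m_D$ for the normalized area measure of a disc $D$, and put
\[
\mu=m_\D+\tfrac1{32}\big(\dt_{1/2}-m_{D(1/2,1/4)}\big).
\]
This is a probability measure with support $\overline\D$, and $\int f\,d\mu=f(0)$ for every $f$ holomorphic near $\overline\D$. However, $U_\mu(1/2)=-\infty$. So a normal element with distribution $m_\D$ is a limit of nilpotents, while one with distribution $\mu$ is not, although the two have the same spectrum and the same holomorphic moments.
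\end{exm}

\end{document}
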